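\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title[Blow up and loss of uniqueness]{Finite time blow up and loss of uniqueness for a smooth modified SQG patch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The modified SQG equations interpolate between the 2D Euler and SQG equations. For the Euler equation, smooth patches stay smooth and bounded solutions are unique. We prove that when the Biot--Savart law is made slightly more singular, a smooth patch need not determine its own future. A single smooth patch in the whole plane, with no force, forms a corner through the hyperbolic flow scenario and then has a continuum of different continuations. Each of these solutions conserves energy, and its boundary is $C^\infty$ except at one point of space-time.
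\end{abstract}

\maketitle

\section{Introduction}

The modified SQG equation for a scalar $\omega(x,t)$ on the plane is
\begin{equation}\label{msqg}
\partial_t\omega+(u\cdot\nabla)\omega=0,\qquad u(x,t)=\int_{\mathbb R^2}\frac{(x-y)^\perp}{|x-y|^{2+2\alpha}}\,\omega(y,t)\,dy,
\end{equation}
where $x^\perp=(-x_2,x_1)$. It is the 2D Euler equation for $\alpha=0$ and the SQG equation for $\alpha=\frac12$. A patch is a weak solution which is the characteristic function of a moving domain $P(t)$. When $\alpha=0$, bounded compactly supported solutions are unique \cite{Yud}, and a smooth patch boundary remains smooth forever \cite{Chemin}, \cite{BC}. When $0<\alpha<\frac12$, a smooth embedded closed curve generates a unique smooth patch solution for a short time, and this solution continues as long as the arc-chord constant and the Sobolev norms of the boundary stay bounded \cite{Gancedo}, \cite{KYZ}. One wants to know how such a solution can break down, and whether the equation determines what happens next.

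The best understood route to blow up in two dimensions is the hyperbolic flow scenario of Luo and Hou \cite{LH}. Kiselev and \v Sver\'ak \cite{KS} showed that near a hyperbolic point on a wall the velocity is essentially a linear strain, with a rate which is a sum of contributions from all larger scales. Choi, Kiselev and Yao \cite{CKY} distilled this into the law
\begin{equation}\label{cky}
u(x)=-x\,\Omega(x),\qquad \Omega(x)=\int_x^1\frac{\omega(y)}y\,dy,
\end{equation}
and proved blow up for the resulting 1D model of the Boussinesq system, by forcing a characteristic to reach the origin in finite time. Blow up for the Boussinesq system itself is now known, both with a wall \cite{CH} and, by a different mechanism, without one (see \cite{SWZ} and the references there).

For \eqref{msqg}, the hyperbolic scenario gives singular patches on the half-plane when $\alpha$ is small. This was proved by Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ}, and extended to larger $\alpha$ in \cite{GP}. Jeon and Zlato\v s \cite{JZ} transferred it to the plane by allowing patches that touch initially. Singularities of smooth patches in the plane were observed numerically in \cite{CFMR}, \cite{SD}, and self-similar unbounded patches are studied in \cite{GSP}. The blow up theorems for patches just mentioned stop at the singular time. Non-uniqueness, on the other hand, has been proved for \eqref{msqg} with an external force \cite{CFMS}, following Vishik \cite{Vishik}, and for very rough solutions of SQG by convex integration \cite{BSV}.

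In this paper we follow a hyperbolic flow singularity through the blow up time, and show that uniqueness is lost there. We put the singular time at $t=0$ and write $\T=\mathbb R/2\pi\mathbb Z$. The next three sections construct a solution that passes through a singularity. In the last section we use it to prove our main result.

\begin{thm}\label{main}
There is $\alpha_0>0$ such that for every $\alpha\in(0,\alpha_0)$ there exist $T,t_1>0$ and continuous maps $x^a:\T\times[-T,t_1]\to\mathbb R^2$, $a\in[0,1]$, with the following properties.
\begin{enumerate}
\item Each $x^a(\cdot,t)$ is a bi-Lipschitz parametrization of the boundary of a bounded domain $P^a(t)$, and the characteristic function of $P^a(t)$ is a weak solution of \eqref{msqg}.
\item Each $x^a$ is $C^\infty$ away from the single point $(s,t)=(0,0)$.
\item For $t\ne0$ the maximal curvature of $\partial P^a(t)$ is comparable to $e^{1/t^2}$. At $t=0$ the boundary has a corner, in the sense that for all small $s>0$ the chords from $x^a(0,0)$ to $x^a(\pm s,0)$ make an angle $\frac\pi2+O(\alpha)$.
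\item For $t\le0$ the domain $P^a(t)$ does not depend on $a$. For every $t\in(0,t_1]$ the domains $P^a(t)$, $a\in[0,1]$, are pairwise distinct.
\end{enumerate}
\end{thm}

The main assertion is (4). It shows that Yudovich's theorem fails for all small $\alpha>0$, with no force, for one smooth simply connected initial patch. Neither regularity away from the singular point nor conservation of area and energy selects a continuation. Indeed, these quantities are conserved for $t\neq0$ and are continuous at $t=0$.

The idea of the proof is as follows. A corner with a right angle creates a strain along its two sides, which obeys \eqref{cky} with $\omega(y)=y^{-2\alpha}$. Fluid enters along one side and leaves along the other. The corner can be rounded off by a hyperbola of any size $\ell$, and we prescribe $\ell(t)=e^{-1/t^2}$. Perturbations of the outgoing side decay forward in time, and those of the incoming side decay backward in time, so we solve a two-point problem. This gives a patch whose corner forms and heals at once. Next, in logarithmic polar coordinates the corner is a strip whose sides move in opposite directions. Long waves on this strip turn out to grow at a rate of at least $\ell(t)^{-2\alpha}$. This rate is not integrable at $t=0$, so a perturbation can grow out of nothing.

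Several ingredients come from earlier work. The dominance of the strain is the key lemma of \cite{KS}, and a small exponent is exploited in a related way in \cite{KRYZ} and \cite{Elgindi}. Denisov \cite{Denisov} used hyperbolically rounded corners for Euler patches in an external strain. The two-point problem is a form of the Lyapunov--Perron method; a different one underlies the Euler blow up in \cite{OAI}. The instability is a relative of Rayleigh's instability of a vorticity strip \cite{Rayleigh}. The passage from instability to non-uniqueness is the principle of Jia and \v Sver\'ak \cite{JS} and Vishik \cite{Vishik}, although our solution is not self-similar.

The theorem has two limitations. The number $\alpha_0$ is small and we do not compute it, so the SQG equation is not covered. Also, the initial patch is specially prepared, and we make no claim about generic data.

\section{The contour equation near a hyperbolic point}

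We identify $\mathbb R^2$ with $\mathbb C$ and set
$$\gamma=2\alpha,\qquad T=\gamma^4,\qquad G(r)=\frac{r^{-\gamma}-1}\gamma .$$
The number $\gamma$ is always assumed to be small. A prime denotes evaluation at $s'$, never a derivative, and $|s-s'|$ is the distance on $\T$. If $x(s)$ runs counterclockwise along $\partial P$, then
\begin{equation}\label{vel}
u(X)=\int_\T G(|X-x'|)\,x_s'\,ds'=-i\nabla\Psi(X),\qquad \Psi(X)=\int_PG(|X-Y|)\,dY.
\end{equation}
A smooth family of embedded curves is a patch solution if and only if $x_t+vx_s=u(x)$ for some real function $v$.

Until the end of Section~\ref{smooth} we take $\ell(t)=e^{-1/t^2}+\eps$, with $|t|\le T$ and small $\eps>0$. Then $|\ell_t|\le\ell^{1-\gamma/2}$, and $|\partial_t^j\ell|\le C_{j,\beta}\ell^{1-\beta}$ for all $\beta>0$. Constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ are independent of $\gamma$, $\eps$ and $t$. Constants $C$ may depend on $\gamma$, but not on $\eps$ or $t$. Define
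\begin{gather*}
\rho=\sqrt{4\sin^2(s/2)+\ell^2},\qquad\theta=\rho_s=\frac{\sin s}\rho,\qquad D=\rho\,\partial_s,\qquad d\sigma=\frac{ds}\rho,\\
Z=\sin s+i\rho,\qquad N=\frac{i\rho}{\overline{Z_s}},\qquad \varpi=\frac{\ell^2}{\rho^2}+\rho^2,\\
\Omega=\frac{\rho^{-\gamma}}\gamma,\qquad\Lambda=\Omega+\gamma^{-3},\qquad E=(\gamma+\rho^{\gamma/2})\Omega\le2\gamma\Lambda.
\end{gather*}
The curve $Z$ is a drop whose tip is close to a hyperbola, and $N$ is normal to it. The function $\Omega$ will be the strain rate, and $E$ the size of the errors. We have $|Z_s|\sim1$, $|\rho_t|\le\rho^{1-\gamma/2}$, and
\begin{equation}\label{geom}
\begin{gathered}
DZ=i\bar Z+O(\rho^3),\qquad \im(N\overline{DZ})=\rho^2,\qquad D\theta=1-\theta^2+O(\rho^2),\\
0\le1-\theta^2\le\varpi,\qquad\int_\T\varpi\,d\sigma\lesssim1 .
\end{gathered}
\end{equation}
The remainders here keep their size under $D$. Call $a(s,t)$ a \emph{symbol} if $|D^ka|\lesssim1$ and $|\partial_t^jD^ka|\le C\rho^{-\beta}$ for all $j,k$ and all $\beta>0$. The functions $\theta$, $Z/\rho$, $N/\rho$ are symbols. So are their time derivatives, and $\rho_t/\rho$, after multiplication by $\rho^{\gamma/2}$.

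We use the norms
$$|g|_\beta=\sup_\T\rho^\beta|g|,\qquad\|g\|_{k,\beta}^2=\sum_{j\le k}\sup_{r>0}\int_\T|D^jg|^2\rho^{2\beta}\frac{\rho r}{\rho^2+r^2}\,d\sigma,\qquad\|g\|_k=\|g\|_{k,0}.$$
Thus $\|g\|_{k,\beta}$ is equivalent to the uniformly local $H^k$ norm of $\rho^\beta g$ in the variable $\sigma$. In particular $\|g\|_{0,\beta}\lesssim|g|_\beta\lesssim\|g\|_{1,\beta}$, and for $k\ge1$ the usual product estimates hold, with the weights adding up.

The direction of the strain at a given scale is set by the larger scales, and may turn slowly from one scale to another. To follow it we need two averaging operators. Let $q=\rho'^2/(\rho^2+\rho'^2)$, $m=\min(\rho/\rho',\rho'/\rho)$, and
$$Ag=\frac\gamma2\int_\T q\,\Big(\frac\rho{\rho'}\Big)^\gamma g'\,d\sigma',\qquad Bg=\frac\gamma2\int_\T q\,g'\,d\sigma'.$$

\begin{lem}\label{AB}
Let $0\le b\le\frac12$.
\begin{enumerate}
\item $A1=1-\rho^\gamma+O(\gamma)$ and $A\rho^{-b}\le(\frac\gamma{\gamma+b}+O(\gamma))\rho^{-b}$. If $b\ge\frac\gamma2$, then $B\rho^{-b}\lesssim\rho^{-b}$.
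\item $|D^jAg|_b+|D^jBg|_b\lesssim\gamma|g|_b$ for $j\ge1$, and
$$|Bg(s)-Bg(s')|\lesssim\gamma\,|\log m|\,\min(\rho,\rho')^{-b}|g|_b.$$
\item The operator $R=A+AB-(A1+\rho^\gamma)B$ satisfies $|Rg|_b\lesssim\gamma|g|_b$. If $b\ge\frac\gamma2$, then $(1-A)(1+B)=1+O(\gamma)$ in the operator norm of $|\cdot|_b$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $|\theta|\,d\sigma=|d\rho|/\rho$ and $1-|\theta|\le\varpi$, for $r$ in the range of $\rho$ and $0<c\le1$ we have
\begin{equation}\label{int}
\int_{\rho'>r}\rho'^{-c}\,d\sigma'=\frac2c(r^{-c}-1)+O(r^{-c}).
\end{equation}
Moreover, $q-1_{\rho'>\rho}$ and $(\rho\partial_\rho)^jq$, $j\ge1$, are $O(m^2)$. This gives (1) and (2).

The kernel of $R$ is $\frac\gamma2$ times
$$q(s,s'')\Big[\Big(\frac\rho{\rho''}\Big)^\gamma-\rho^\gamma-A1\Big]+\frac\gamma2\int q(s,s')\Big(\frac\rho{\rho'}\Big)^\gamma q(s',s'')\,d\sigma'.$$
The bracket is $(\rho/\rho'')^\gamma-1+O(\gamma)$. If $\rho''<\rho$, both terms are therefore $O(\gamma\rho''/\rho)$. If $\rho''\ge\rho$, replace $q(s,s'')$ by $1$ and $q(s',s'')$ by $1-1_{\rho'>\rho''}$, at the cost $O(\gamma(\rho/\rho'')^\gamma)$. Then $A1$ cancels, and by \eqref{int} what is left is also $O(\gamma(\rho/\rho'')^\gamma)$. Integrating in $s''$ gives the bound for $R$. Finally, $(1-A)(1+B)=1-R+(1-A1-\rho^\gamma)B$.
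\end{proof}

To a real function $\eta$ with $\|\eta\|_4\le\sqrt\gamma$ we associate the curve
\begin{equation}\label{ansatz}
z=e^{i\phi}y,\qquad y=Z+\eta N,\qquad\phi=B(\theta\eta/2).
\end{equation}
The curve $Z$ is bi-Lipschitz uniformly in $\ell\in[0,1]$: for $|s|,|s'|\le1$ look at its real part, and for other pairs use compactness. Since $|(\eta N)_s|\lesssim\sqrt\gamma$ and $|\phi-\phi'|\min(\rho,\rho')\lesssim\gamma|s-s'|$, it follows that
\begin{equation}\label{arc}
|z|\sim\rho,\qquad|z-z'|\sim|s-s'|.
\end{equation}

We need a name for the maps of $\eta$ that lose no derivatives. A time dependent map $\eta\mapsto\cG(\eta)$ is \emph{regular} if for each $k\ge4$ it is smooth in $(t,\eta)$ as a map from $H^k$ to $H^k$, and has the following two properties.

\smallskip
\noindent(R1) If $n\ge0$, $\beta_i\ge0$ and $\beta=\beta_1+\dots+\beta_n\le\frac18$, then
$$\|\partial_\eta^n\cG(\eta)[\eta_1,\dots,\eta_n]\|_{k,\beta}\lesssim\prod\|\eta_i\|_{k,\beta_i},$$
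with a constant depending on $k$, $n$, $\|\eta\|_k$. The partial derivatives $\partial_t^j\cG$ obey the same bound with any larger $\beta$ on the left, and with a constant $C$.

\smallskip
\noindent(R2) There is a function $c=c(\eta)$, the same for all $k$, such that for every $\delta>0$
$$\|D^k\cG(\eta)-cD^k\eta\|_0\le\delta\|\eta\|_k+C_\delta,\qquad\|D^k\partial_\eta\cG(\eta)\zeta-cD^k\zeta\|_0\le\delta\|\zeta\|_k+C_\delta\|\zeta\|_{k-1}.$$
Here $C_\delta$ depends on $\|\eta\|_{k-1}$ in the first bound, and on $\|\eta\|_k$ in the second.

\smallskip
We call $c$ the \emph{local coefficient}. Testing with rapidly oscillating $\zeta$ shows that $c$ is bounded pointwise by the local operator norm of $\partial_\eta\cG$ for $k=4$. The same definitions apply to maps of several functions.

Symbols, $\eta$ and $D\phi/\gamma$ are regular, and so are sums, products and smooth functions of regular maps. Consider also an integral in $d\sigma'$ of a smooth function of $s,s',t$ and of $\eta,\eta',D\eta',D\phi',\phi'-\phi$. Suppose that all derivatives of the integrand in the last five arguments, and under $D$, are bounded by
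\begin{equation}\label{far}
m^{1/2}\qquad\text{or}\qquad\gamma q(\rho/\rho')^\gamma,
\end{equation}
and that time derivatives cost a factor $C\min(\rho,\rho')^{-\beta}$ for any $\beta>0$. Then the integral is regular. Indeed, $D$ does not act on the primed quantities, and the kernels \eqref{far} remain integrable after multiplication by $(1+\gamma|\log m|)^n\max(1,\rho/\rho')^{1/4}$, which accounts for the weights and for Lemma~\ref{AB}(2).

Next we isolate the singular part of \eqref{vel}. Fix an even cutoff $\chi$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$, and put
\begin{gather*}
K_0=\chi\Big(\frac{s'-s}\rho\Big)\big(G(|z-z'|)-G(\rho)\big),\qquad\mu_0=\frac1\rho\int K_0\,ds',\\
\cD_0g=\int K_0\,g_s'\,ds',\qquad\cD g=\cD_0g-\mu_0Dg=\int K_0\,(g_s'-g_s)\,ds'.
\end{gather*}

\begin{lem}\label{near}
Let $k\ge4$, $0\le\beta\le\frac18$ and $\delta>0$.
\begin{enumerate}
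\item The operator $\rho^\gamma\cD$ is bounded from $\|\cdot\|_{k+1,\beta}$ to $\|\cdot\|_{k,\beta}$, and depends on $(t,\eta)$ as in {\rm(R1)}. The map $\rho^\gamma\mu_0$ satisfies {\rm(R1)} with $k-1$ on the left. For $j\le k$,
$$\|\rho^\gamma[D^j,\cD]g\|_{0,\beta}\lesssim\|g\|_{k,\beta},\qquad\|\rho^\gamma\cD_0g\|_{0,\beta}\le\delta\|g\|_{1,\beta}+C_\delta\|g\|_{0,\beta}.$$
\item For a symbol $a$, the map $(\eta,g)\mapsto\rho^\gamma[\cD,a]g$ is regular.
\item If $\|g\|_4\le1$, then $D^k\cD g=\cD D^kg-k(D\mu_0)D^kg+\rho^{-\gamma}(cD^k\eta+r)$. Here $c=O(1)$ does not depend on $k$, and $\|r\|_0\le\delta\|(\eta,g)\|_k+C_\delta$, where $C_\delta$ depends on $\|(\eta,g)\|_{k-1}$.
\item If $W>0$ and $|DW|\lesssim W$, then $|\int g\,\cD_0g\,W\,d\sigma|\lesssim\int\rho^{-\gamma}g^2W\,d\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
All statements are local. Near $(s_0,t_0)$, rescale lengths by $\rho(s_0,t_0)$, so that $\rho$, $Z$, $N$ and $\phi-\phi(s_0)$ become uniformly smooth on an interval of unit size. Put $h=s'-s$ and differentiate in $s$ at fixed $h$. The kernel $\rho^\gamma K_0$ becomes $K=\chi(h/\rho)G(|h||\Delta|/\rho)$, where $\Delta=(z'-z)/h$. By \eqref{arc}, $|\Delta|\sim1$. Also $\Delta$ is bounded in $H^{k-1}$ and $h\Delta$ in $H^k$. Hence
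\begin{equation}\label{ker}
\|K(\cdot,h)\|_{H^{k-1}}+|h|\,\|K(\cdot,h)\|_{H^k}+|h|\,\|\partial_hK(\cdot,h)\|_{L^\infty}\lesssim|h|^{-1/2}.
\end{equation}
The derivatives of $K$ in $\eta$ and $t$ satisfy the same bound, with the factors required in (R1). On the other hand, if $g\in H^k$, then $g_s'-g_s$ is $O(1)$ in $H^{k-1}$ and $O(h)$ in $H^{k-2}$. So in the Leibniz expansion of $\partial_s^k[K(g_s'-g_s)]$, every term in which $K$ is differentiated is $O(|h|^{-1/2})$ in $L^2$. The integrand of $[\cD,a]g$ is
$$K\big[(a'-a)g_s'+a_s'g'-a_sg\big].$$
It is treated in the same way, except that in the term $K(a'-a)\partial_s^{k+1}g'$ we integrate by parts in $h$. The same integration by parts shows that $[\cD,a]$ is bounded on $L^2$, so we may pass from $\partial_s$ to $D$.

Call an integral $\int K_*g'\,dh$ \emph{weakly singular} if $|K_*|\lesssim|h|^{-1/2}$ and $|\partial_hK_*|\lesssim|h|^{-3}$. Cutting off smoothly at $|h|=\delta$ and integrating by parts outside, we get
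\begin{equation}\label{weak}
\Big\|\int K_*\,g_s'\,dh\Big\|_{L^2}\lesssim\delta^{1/2}\|g_s\|_{L^2}+\delta^{-3}\|g\|_{L^2}.
\end{equation}
In particular this applies to $\cD_0$. In the expansions above, each term with exactly $k$ derivatives on $\eta$ or $g$ is either a weakly singular integral or a multiple of $\partial_s^k\eta(s)$ or $\partial_s^kg(s)$. There are three sources of such multiples. The first is $\partial_s^k\Delta=(\partial_s^kz'-\partial_s^kz)/h$, the second is $a_s\partial_s^kg$, and their coefficients do not depend on $k$. The third is $-kK_s\partial_s^kg$, which gives the term with $D\mu_0$ in (3). Terms with $\partial_s^{k-1}\Delta$ carry a factor $O(h)$, so they involve only $k-1$ derivatives. This proves (1)--(3).

The form in (4) is $\iint Mg\,g_s'\,ds\,ds'$ with $M=WK_0/\rho$. Split $M$ into its symmetric and antisymmetric parts $M_+$ and $M_-$. The form equals
$$-\iint\Big(\tfrac12(\partial_s+\partial_{s'})M_++\partial_{s'}M_-\Big)g\,g'\,ds\,ds'.$$
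Since $G(|z-z'|)$ is symmetric, it enters $M_-$ with a Lipschitz factor that vanishes on the diagonal. So the rescaled kernel is $O(\rho^{-\gamma}W|h|^{-1/2})$, and (4) follows.
\end{proof}

We say that a map $\cG$ is \emph{negligible} if $\cG/\Omega$ is regular and
$$\|\cG(0)/E\|_k\lesssim1,\qquad\|E^{-1}\partial_\eta\cG(0)\zeta\|_{k,\beta}\lesssim\|\zeta\|_{k,\beta}\qquad(k\ge4,\ 0\le\beta\le\tfrac18).$$
We write $\simeq$ for equality up to a negligible map. The product of a negligible map and a regular map is negligible. By Taylor's formula, a negligible map satisfies, for $k=4,5$ and $\|\eta\|_5\le\sqrt\gamma$,
\begin{equation}\label{negl}
\|\cG(\eta)/\Lambda\|_k\lesssim\gamma,\qquad\|\Lambda^{-1}\partial_\eta\cG(\eta)\zeta\|_{k,\beta}\lesssim\sqrt\gamma\,\|\zeta\|_{k,\beta}.
\end{equation}
Its local coefficient is therefore $O(\sqrt\gamma\Lambda)$.

\begin{prop}\label{normal}
There are real valued maps $\mu(\eta)$ and $F(\eta)$ with the following properties. The map $F$ is negligible, $\mu/\Omega$ is regular, and $\|(\mu(0)-\Omega)/E\|_k\lesssim1$. Put
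$$\mu_*=\mu+\mu_0,\qquad\cT=\mu D-\cD=\mu_*D-\cD_0.$$
If $\eta$ is a smooth solution of
\begin{equation}\label{eta}
(\partial_t+\cT+2\Omega\theta)\eta=2\theta A(\Omega\eta)+F(\eta)
\end{equation}
with $\|\eta\|_4\le\sqrt\gamma$, then the curve \eqref{ansatz} and its velocity \eqref{vel} satisfy
\begin{equation}\label{contour}
z_t+\mu_*Dz=u(z)-u(0).
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1.} We compute the strain. Write
$$u(z)-u(0)=\cD_0z+\int K_1Dz'\,d\sigma',\qquad K_1=G(|z-z'|)-G(|z'|)-K_0.$$
Let $\zeta=e^{i(\phi'-\phi)}y'$. Where $\chi\ne1$ we have $|y-\zeta|\sim\rho+\rho'$. Expanding in $y$ when $\rho'\gg\rho$, and estimating directly otherwise, we find
$$K_1=q\,\re(y\bar\zeta)|\zeta|^{-2-\gamma}+O(m^{1/2}\rho^{1-\gamma}/\rho'),$$
and likewise for derivatives. By \eqref{far},
$$\frac{e^{-i\phi}}\rho\int K_1Dz'\,d\sigma'\simeq\frac{yS_0+\bar yS_1}{2\rho},\qquad S_j=\int q\,|\zeta|^{-\gamma}\Big(\frac\zeta{\bar\zeta}\Big)^jD'\log\zeta\,d\sigma',$$
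where $D'=\rho'\partial_{s'}$, and the maps $S_j/\Omega$ are regular. We claim that
\begin{equation}\label{strain}
S_0\simeq0,\qquad S_1\simeq2i\Omega.
\end{equation}
A derivative $D$ falls on $q$ or on $\phi$, and gains a factor $\gamma$ in either case. So only pointwise bounds are needed. We have $|Z|^{-\gamma}=\rho^{-\gamma}(1+O(\gamma))$ and
$$D\log Z=\theta+O(\varpi),\qquad Z/\bar Z=i\theta+O(\varpi),\qquad N/Z=i\theta/2+O(\varpi).$$
At $\eta=0$ this gives $S_0=O(\gamma\Omega)$, because $\theta$ is odd, and $S_1=2i\Omega A1+O(\gamma\Omega)=2i\Omega+O(E)$.

Now take the first variation at $0$ in a direction $\eta$ with $\|\eta\|_{4,\beta}=1$. The variation of $\log\zeta$ is $X=i(\phi'-\phi)+\eta'N'/Z'$, and that of $S_j$ is
$$\int q\,|Z'|^{-\gamma}\Big(\frac{Z'}{\bar Z'}\Big)^j\big[D'X+(2ij\im X-\gamma\re X)D'\log Z'\big]d\sigma'.$$
The terms with $D'\phi'$ and $\gamma\re X$ are $O(\gamma\Omega\rho^{-\beta})$. So is the term with $D'(\eta'N'/Z')$, after an integration by parts, since the derivative of the other factors is $O(\rho'^{-\gamma}(m^2+q\varpi'+q\gamma))$. The remaining term occurs only for $j=1$. Up to an error of the same size it equals
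$$-2\int q\,\rho'^{-\gamma}\big(\phi'-\phi+\theta'\eta'/2\big)d\sigma'=-4\Omega(R+\rho^\gamma B)(\theta\eta/2)=O(E\rho^{-\beta}),$$
by Lemma~\ref{AB}. This cancellation is the reason for the choice of $\phi$, and it proves \eqref{strain}.

\smallskip
\noindent\textbf{Step 2.} With $\psi=\phi_t$, equation \eqref{contour} reads
\begin{equation}\label{vector}
(\eta_t+\mu D\eta-\cD\eta)N+\mu\tau=V-i\psi y,
\end{equation}
where $\tau=DZ+\eta DN+i(D\phi)y$ and
$$V=e^{-i\phi}\Big(\int K_1Dz'\,d\sigma'+[\cD,e^{i\phi}Z]1+[\cD,e^{i\phi}N]\eta\Big)-Z_t-\eta N_t.$$
The proof of Lemma~\ref{near}(2) applies to the two commutators, because only local differences of $\phi$ occur in them. Together with \eqref{strain} and \eqref{geom}, this gives
$$V/\rho\simeq i\Omega\bar y/\rho\simeq\Omega\big(\tau+(i\bar N-DN)\eta\big)/\rho.$$
Decompose complex numbers as $X=X^NN+X^\tau\tau$ with real components, so that $X^N=\im(X\bar\tau)/\im(N\bar\tau)$. Applying $D$ to the identity $\im(N\overline{DZ})=\rho^2$, and using $D^2Z=i\overline{DZ}+O(\rho^3)$, we find that at $\eta=0$
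$$(i\bar N-DN)^N=-2\theta+O(\rho^2).$$
Hence $V^N\simeq-2\Omega\theta\eta$. Also, at $\eta=0$ we have $V^\tau=\Omega+O(E)$ and $(iy)^N=\theta(1+\cos s)$. Equation \eqref{vector} is equivalent to
\begin{equation}\label{two}
\mu=V^\tau-\psi(iy)^\tau,\qquad\eta_t=g_0-\psi g_1,
\end{equation}
where $g_0=\cD\eta+V^N-V^\tau D\eta$ and $g_1=(iy)^N-(iy)^\tau D\eta$.

\smallskip
\noindent\textbf{Step 3.} We eliminate $\psi$. Let $B_1$ be the time derivative of the operator $\eta\mapsto B(\theta\eta/2)$. It satisfies $|B_1\eta|_{\beta+\gamma/2}\lesssim|\eta|_\beta$, and so do its derivatives under $D$. We \emph{define} $\psi(\eta)$ by
\begin{equation}\label{psi}
\psi+B(\theta g_1\psi/2)=B(\theta g_0/2)+B_1\eta.
\end{equation}
Then the second equation in \eqref{two} implies $\phi_t=\psi$, as it should.

We have $\theta g_1/2=1+O(\varpi+\|\eta\|_4)$, and $g\mapsto B(\varpi g)$ has norm $O(\gamma)$. By Lemma~\ref{AB}(3), the operator on the left of \eqref{psi} has a uniformly bounded left inverse in $|\cdot|_b$ for $\frac\gamma2\le b\le\frac12$. It is an inverse, since $B$ is compact. At $\eta=0$ it equals $1-A+O(\gamma)$. Differentiating \eqref{psi} in $\eta$ and $t$, and using Lemma~\ref{AB}(2) for the derivatives in $s$, we see that $\psi/\Omega$ is regular with local coefficient $0$.

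The weight $E$ is a sum of two admissible powers of $\rho$, and $g_0(0)=O(E)$. Thus $\psi(0)=O(E)$. The first variation of $g_0$ at $0$, normalized as in Step 1, is $-2\Omega\theta\eta-\Omega D\eta+O(E\rho^{-\beta})$. An integration by parts gives $B(\theta\Omega D\eta)=O(\gamma\Omega\rho^{-\beta})$. So the first variation of $\psi$ is
$$-(1-A)B(\Omega\eta)+O(E\rho^{-\beta})=-A(\Omega\eta)+O(E\rho^{-\beta}).$$
Derivatives $D$ again gain a factor $\gamma$, and therefore $\psi\simeq-A(\Omega\eta)$. It remains to define $\mu$ by \eqref{two} and to put $F=V^N-\psi(iy)^N+2\Omega\theta\eta-2\theta A(\Omega\eta)$.
\end{proof}

For later use we note that if $\|\eta\|_5\le\sqrt\gamma$, then
\begin{equation}\label{mu}
\|(\mu-\Omega)/\Lambda\|_5+\|(\mu_*-\Omega)/\Lambda\|_4\lesssim\gamma+\|\eta\|_5,\qquad D\Omega=O(\gamma\Omega).
\end{equation}

\section{A two-point problem in time}

The term $2\Omega\theta\eta$ in \eqref{eta} damps forward in time for $s>0$, and backward in time for $s<0$. To separate the two effects, we write
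$$\eta=a\cdot p=a_+p_++a_-p_-,\qquad a_\pm=\tfrac14(1\pm\theta)^2.$$
Note that $a_+-a_-=\theta$ and $\frac12\le a_++a_-\le1$. We have
\begin{gather*}
(\partial_t+\cT+2\Omega\theta)\eta=\sum_\pm a_\pm(\partial_t+\cT\pm2\Omega)p_\pm+F_1,\\
F_1=\sum_\pm\Big(\big(\partial_ta_\pm+\mu Da_\pm+2\Omega(\theta\mp1)a_\pm\big)p_\pm-[\cD,a_\pm]p_\pm\Big).
\end{gather*}
By \eqref{geom}, $Da_\pm=-2(\theta\mp1)a_\pm+O(\rho^2)$. Hence $F_1$ and $F_2=(F-F_1)/(a_++a_-)$ are negligible maps of $p$. Let $J$ be convolution in $s$ with a nonnegative mollifier of width $\eps^2$. It is uniformly bounded in all our norms. We consider the problem
\begin{equation}\label{system}
\begin{cases}
(\partial_t+\cT\pm2\Omega)p_\pm=\pm2A(\Omega\,a\cdot p)+F_2(Jp),\\
p_+(-T)=0,\qquad p_-(T)=0,
\end{cases}
\end{equation}
where $\cT$ is evaluated at $a\cdot Jp$. If $J$ is replaced by the identity, then \eqref{system} implies \eqref{eta}.

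\begin{lem}\label{linear}
Let $\cT$ be evaluated at a function $\eta(t)$ with $\|\eta\|_5\le\sqrt\gamma$. Let $k\in\{4,5\}$, $0\le\beta\le\frac18$ and $0\le\varsigma\le1$. If $P=(P_+,P_-)$ is smooth in $s$, is $C^1$ in $t$, and
$$(\partial_t+\cT\pm2\Omega)P_\pm=\pm2\varsigma A(\Omega\,a\cdot P)+g_\pm,$$
then
$$\sup_t\|P\|_{k,\beta}\lesssim S:=\sup_t\|g/\Lambda\|_{k,\beta}+\|P_+(-T)\|_{k,\beta}+\|P_-(T)\|_{k,\beta}.$$
\end{lem}

\begin{proof}
Multiply $P_\pm$ by $e^{-2\gamma^{-3}(T\pm t)}=1+O(\gamma)$. This replaces $\pm2\Omega$ on the left by $\pm2\Lambda$, and changes the terms on the right by factors $1+O(\gamma)$. Let $M_0=\sup_{t,\pm}|P_\pm|_\beta$ and $M_1=\sup_t\|P\|_{k,\beta}$. We argue for $P_+$; for $P_-$ time is reversed.

By Lemma~\ref{AB}(1), $2|A(\Omega\,a\cdot P)|\le(1+O(\gamma))\Omega\rho^{-\beta}M_0$. By Lemma~\ref{near}, $|\cD P|\lesssim\gamma\Omega\rho^{-\beta}M_1$. If $M_0$ is attained by $P_+$ at a time $t>-T$, then $(\partial_t+\mu D)(\rho^\beta|P_+|)\ge0$ at that point. Using \eqref{mu} we obtain
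$$(2-\beta-O(\sqrt\gamma))M_0\le(1+O(\gamma))M_0+O(\gamma M_1+S).$$
So in all cases $M_0\lesssim\gamma M_1+S$.

Next let $U=D^jP_+$ with $j\le k$. By \eqref{mu} and Lemma~\ref{near}(1),
$$(\partial_t+\cT+2\Lambda)U=\Lambda H,\qquad\|H\|_{0,\beta}\lesssim S_*:=\sqrt\gamma M_1+M_0+S.$$
Put $W_r=\rho^{2\beta+1}r/(\rho^2+r^2)$, so that $|DW_r|\le\frac54W_r$, and $I(r,t)=\int U^2W_r\,d\sigma$. By \eqref{mu} and Lemma~\ref{near}(4),
$$\partial_tI+\int\Lambda U^2W_r\,d\sigma\le\int\Lambda H^2W_r\,d\sigma\lesssim\Lambda_rS_*^2,$$
where $\Lambda_r=r^{-\gamma}/\gamma+\gamma^{-3}$. The function $I$ tends to zero as $r\to0$ or $r\to\infty$, so it attains its maximum $I_*$. If this happens at $t>-T$, then $\partial_tI\ge0$ there, and
$$I_*^2\le\int\Lambda U^2W_r\,d\sigma\int\Lambda^{-1}U^2W_r\,d\sigma\lesssim\Lambda_rS_*^2\cdot\Lambda_r^{-1}I_*.$$
Thus $M_1\lesssim\sqrt\gamma M_1+M_0+S$, and the lemma follows.
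\end{proof}

\begin{prop}\label{exist}
For each small $\eps>0$, problem \eqref{system} has a smooth solution with $\sup_t\|p\|_5\lesssim\gamma$.
\end{prop}

\begin{proof}
Consider the ball $\sup_t\|p\|_5\le\gamma^{3/4}$ in $C([-T,T];H^5)$. Given $p$ in this ball, freeze $\cT$ and the right hand side of \eqref{system}, and solve the two linear equations, one forward and one backward. Their coefficients and sources are smooth in $s$, and Lemma~\ref{near} gives energy estimates of every order. So the solution $\mathcal Kp$ exists, depends continuously on $p$, and for fixed $\eps$ is bounded in $C^1([-T,T];H^k)$ for all $k$. Hence $\mathcal K$ is compact.

If $p=\varsigma\mathcal Kp$ with $0\le\varsigma\le1$, then Lemma~\ref{linear} and \eqref{negl} give $\sup_t\|p\|_5\lesssim\gamma$. So $p$ is not on the boundary of the ball, and $\mathcal K$ has a fixed point by the Leray--Schauder theorem. The fixed point is smooth in $s$, and then also in $t$ by the equation.
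\end{proof}

\section{Smoothness away from the singular point}\label{smooth}

Lemma~\ref{linear} cannot be used with arbitrarily many derivatives $D$, since each of them costs a multiple of $\gamma\Omega$. Near the tip we use time derivatives instead, because the shape changes slowly compared to $\Omega$. Away from the tip we use a weight carried by the flow.

\begin{prop}\label{high}
For every $n\ge0$, every $\beta>0$ and all sufficiently small $\eps$, the solution from Proposition~\ref{exist} satisfies
\begin{equation}\label{Hn}
\|p\|_{4+n}+\sum_{j=1}^n\|\partial_t^jp\|_{4+n-j,\beta}\le C_{n,\beta}.
\end{equation}
\end{prop}

Before the proof we record a consequence of the case $n=1$. It gives $|\partial_t\mu_*|+|D\partial_t\mu_*|\le C\Omega\rho^{-\gamma/2}$. Since $\mu_*+\gamma^{-3}\sim\Lambda$, we obtain
\begin{equation}\label{jac}
(\partial_t+\mu_*D)\log(\mu_*+\gamma^{-3})=D\mu_*-\frac{\rho_t}\rho-e_*,\qquad|e_*|+|De_*|\le C\rho^{-\gamma/2},
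\end{equation}
where $e_*=-\rho_t/\rho+(\gamma^{-3}D\mu_*-\partial_t\mu_*)/(\mu_*+\gamma^{-3})$.

\begin{proof}
The case $n=0$ is known. Assume \eqref{Hn} for $n-1$ and all $\beta>0$. Put $k=4+n$, fix $\beta\le\frac\gamma2$, and let
\begin{gather*}
\Pi_j=D^{k-j}\partial_t^jp,\qquad\cO(r)=\sup_t\|\Pi_0\|_{L^2(\{\rho\ge r\},d\sigma)},\\
\cN_0=\sup_t\Big(\|\Pi_0\|_0+\sum_{j=1}^{n-1}\|\Pi_j\|_{0,\beta/2}\Big),\qquad\cN=\cN_0+\sup_t\|\Pi_n\|_{0,\beta}.
\end{gather*}
These quantities are finite, and we need to bound $\cN$ uniformly in $\eps$.

\smallskip
\noindent\textbf{Step 1.} We trade space derivatives for time derivatives. For $0\le j<n$, apply $D^{k-j-1}\partial_t^j$ to \eqref{system}. By (R1), Lemma~\ref{near}(1) and the induction hypothesis,
\begin{equation}\label{trade}
\Pi_{j+1}+\mu_*\Pi_j=\Lambda R_j,\qquad\|R_0\|_0+\sum_{j=1}^{n-1}\|R_j\|_{0,\beta/2}\le\delta\cN+C_\delta
\end{equation}
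for every $\delta>0$. Let $r$ be so small that $\mu_*\ge\Lambda/2$ for $\rho\le2r$. For $\rho\le r$ we solve \eqref{trade} for $\Pi_j$, and use $\rho^{-\beta}/\Lambda\le r^{\gamma/2}$. For $\rho\ge r$ we use \eqref{trade} to express every $\Pi_j$ through $\Pi_0$. Taking $\delta$ small, we get
\begin{equation}\label{N0}
\cN_0\le Cr^{\gamma/2}\cN+C_r(\cO(r)+1).
\end{equation}

\noindent\textbf{Step 2.} The function $P=\partial_t^np$ solves the system of Lemma~\ref{linear} with $\varsigma=1$. The terms in the source which contain $P$ are
$$\partial_pF_2(Jp)JP-\big(\partial_\eta\cT[a\cdot JP]\big)p.$$
After division by $\Lambda$, their $\|\cdot\|_{4,\beta}$ norm is $O(\sqrt\gamma)\|P\|_{4,\beta}$, with a constant independent of $n$. This follows from \eqref{negl} and $\|p\|_5\lesssim\gamma$. For $n\ge2$ there is also the term $-n(\frac d{dt}\cT)\partial_t^{n-1}p$, which contributes at most $C\|\partial_t^{n-1}p\|_{5,\beta/2}\le C(\cN_0+1)$. All other terms are bounded by (R1) and the induction hypothesis.

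Since $p_+(-T)=0$, the equation and the induction hypothesis bound $\partial_t^jp_+(-T)$ in $\|\cdot\|_{k-j,\beta}$, successively for $j=1,\dots,n$. The same holds for $p_-$ at $t=T$. Lemma~\ref{linear} now gives $\cN\le C(\cN_0+1)$. By \eqref{N0}, there is $r_0>0$ such that
\begin{equation}\label{inner}
\cN\le C(\cO(r_0)+1).
\end{equation}
If $n=1$, then $\cO(r_0)\le C$ by Proposition~\ref{exist}, and we are done. From now on $n\ge2$, so that \eqref{jac} is available.

\smallskip
\noindent\textbf{Step 3.} We estimate $\cO(r_0)$. Apply $D^k$ to \eqref{system}. By (R2) and Lemma~\ref{near}(3), for small $\eps$,
\begin{equation}\label{top}
\Big(\partial_t+\cT+k\Big(D\mu_*-\frac{\rho_t}\rho\Big)\pm2\Omega\Big)\Pi_{0,\pm}=(cJ\Pi_0)_\pm+\Lambda H_\pm,\qquad\|H\|_0\le\delta\cN+C_\delta.
\end{equation}
The matrix $c$ collects the local coefficient of $F_2$, that of $\mu$ multiplied by $Dp$, and the one from Lemma~\ref{near}(3). So $|c|\lesssim\sqrt\gamma\Lambda$, with a constant independent of $k$.

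We remove the term proportional to $k$ by a weight. Let $0\le\vartheta\le1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $r<r_0/2$ put $\vartheta_1=\vartheta(2\rho/r)$, and solve
$$(\partial_t+\vartheta_1\mu_*D)\nu=\vartheta_1e_*,\qquad\nu(-T)=0.$$
Then $|\nu_s|\le C_r$. We claim that $|\nu|\le C$ independently of $r$. Indeed, $D(\theta\rho^{\gamma/2})\ge\frac\gamma4\rho^{\gamma/2}$ for small $\rho$, and $\partial_t(\theta\rho^{\gamma/2})=O(1)$. Hence
$$(\partial_t+\vartheta_1\mu_*D)(\theta\rho^{\gamma/2})\ge\tfrac18\vartheta_1\rho^{-\gamma/2}-C.$$
As $\theta\rho^{\gamma/2}$ is bounded, so is the integral of $\vartheta_1\rho^{-\gamma/2}$ along any characteristic. This proves the claim.

Let $W=\vartheta(\rho/r)\rho^{1/8}(\mu_*+\gamma^{-3})^ke^{k\nu}$ and $U=W\Pi_0$. By \eqref{jac} and \eqref{top},
$$(\partial_t+\cT\pm2\Omega)U_\pm=\tfrac18(\mu_*\theta+\rho_t/\rho)U_\pm+(cJU)_\pm+S_\pm.$$
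The source $S$ consists of four terms. Three of them are $W\Lambda H$, $c[W,J]\Pi_0$ and $[W,\cD_0]\Pi_0$. Their $L^2(d\sigma)$ norms are at most $\delta\cN+C_{r,\delta}$. For the second we take $\eps$ small, and for the third we use \eqref{weak}, since $[W,\cD_0]$ is weakly singular. The fourth term comes from differentiating $\vartheta(\rho/r)$. It is supported in $r\le\rho\le2r$, and by \eqref{trade} it is bounded there by
$$Cr^{1/8}\Lambda^{k+1}|\Pi_0|\le Cr^{1/8}\Lambda^5|\Pi_n|+C_r\sum|R_j|.$$
Since $5\gamma+\beta<\frac1{16}$, we conclude that $\|S\|_{L^2}\le(Cr^{1/16}+\delta)\cN+C_{r,\delta}$.

Now add the forward $L^2(d\sigma)$ energy estimate for $U_+$ to the backward one for $U_-$. Both start from zero. By Lemma~\ref{near}(4) and \eqref{mu}, the quadratic terms other than the damping $2\int\Omega|U|^2$ are at most $(\frac18+O(\sqrt\gamma))\int\Lambda|U|^2$. The part with $\Omega$ is absorbed by the damping, and the part with $\gamma^{-3}$ is absorbed because $\gamma^{-3}T=\gamma$. Thus $\sup_t\|U\|_{L^2}\lesssim\sup_t\|S\|_{L^2}$. On $\{\rho\ge r_0\}$ the weight $W$ has a positive lower bound independent of $r$. So
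$$\cO(r_0)\le C(r^{1/16}+\delta)\cN+C_{r,\delta}.$$
Inserting this into \eqref{inner}, and taking $r$ and $\delta$ small, completes the induction.
\end{proof}

From now on $\ell=e^{-1/t^2}$.

\begin{prop}\label{base}
There is a map $x:\T\times[-T,T]\to\mathbb C$ with properties {\rm(1)--(3)} of Theorem~\ref{main}. For $t\ne0$ it is a translate of a curve \eqref{ansatz} with $\|\eta\|_5\lesssim\gamma$ and $\|\eta\|_k\le C_k$ for all $k$. It satisfies $x_t+vx_s=u(x)$ with $v=\rho\mu_*$, and \eqref{jac} holds.
\end{prop}

\begin{proof}
Let $z_\eps$ be the curve \eqref{ansatz} with $\eta=a\cdot p$, and let $u_\eps$ be its velocity. By Proposition~\ref{high}, $|\partial_t^jD^kz_\eps|\le C\rho^{1-\beta}$ for all $j,k$ and $\beta>0$. Hence all time derivatives of $u_\eps(0)=\int G(|z_\eps|)Dz_\eps\,d\sigma$ are bounded. Along a sequence $\eps\to0$, the functions $p$ and $z_\eps$ converge with all derivatives, locally away from $(0,0)$. By \eqref{arc}, $z_\eps$ also converges uniformly, and the limit $z$ satisfies \eqref{arc}.

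For $t\ne0$ the mollifier disappears in the limit, so \eqref{eta} and \eqref{contour} hold. Put $x=z+\int_0^t\lim u_\eps(0)\,dt$. It is a classical patch solution for $t\ne0$. The patch is continuous in $L^1$ at $t=0$, so it is a weak solution on the whole interval.

For $t\neq0$ we have $|x_{ss}|\lesssim1/\rho$. At $s=0$ we have $x_s=e^{i\phi}(1+O(\gamma))$ and $x_{ss}=e^{i\phi}(i+O(\gamma))/\ell$. This gives the curvature bound. At $t=0$ we have $z=e^{i\phi}Z(1+O(\gamma))$, where $\phi$ is even in $s$ and $Z=s+i|s|+O(|s|^3)$. This gives the corner.
\end{proof}

\section{Non-uniqueness after the blow up time}

We now perturb the solution of Proposition~\ref{base} for small $t>0$. Write $X\wedge X_1=\im(\bar XX_1)$. We describe a nearby patch as a normal graph, and measure it by the density $f$ of the added area:
$$\tilde x=x+X,\qquad X=-i\zeta x_s,\qquad f=X\wedge(x_s+\tfrac12X_s)=|x_s|^2\zeta+\tfrac12(x_s\wedge x_{ss})\zeta^2.$$
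Here $\zeta$ is a small real function. In the first lemma we allow losses by powers of $\ell$ everywhere, except in the growth rate of the highest derivative.

\begin{lem}\label{pert}
There is $N_0$ such that, as long as $\|f\|_{H^4}\le\ell^{N_0}$, the curve $\tilde x$ is bi-Lipschitz and the patch equation for it takes the form
\begin{equation}\label{feq}
f_t+(vf)_s=\partial_s\int G(|x-x'|)f'\,ds'+Q,\qquad\int Q\,ds=0,\qquad\|Q\|_{L^2}\le\ell^{-N_0}\|f\|_{H^4}^2.
\end{equation}
Let $W=\rho(\mu_*+\gamma^{-3})$ and $Y_k=\int W^{2k+1}|\partial_s^kf|^2ds$. For $k\ge4$, smooth solutions satisfy
\begin{equation}\label{Yk}
\frac d{dt}Y_k\le C_k\ell^{-\gamma/2}Y_k+C_k\ell^{-N_k}\|f\|_{L^2}^2,
\end{equation}
where $C_k$ also depends on an upper bound for $\|f\|_{H^{k-1}}$.
\end{lem}

\begin{proof}
By \eqref{vel}, the patch equation is $\tilde x_t\wedge\tilde x_s=\partial_s\tilde\Psi(\tilde x)$. Subtracting the same equation for $x$, we get
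\begin{equation}\label{exact}
\begin{gathered}
f_t=\partial_s\big[X\wedge(x_t+\tfrac12X_t)+\tilde\Psi(\tilde x)-\Psi(x)\big],\\
\partial_s\tilde\Psi(\tilde x)=\int G(|\tilde x-\tilde x'|)\,\tilde x_s'\wedge\tilde x_s\,ds'.
\end{gathered}
\end{equation}
Note that $X\wedge X_t=\zeta^2x_s\wedge x_{st}$ contains no derivative of $\zeta$. The linear part of the bracket is
$$X\wedge(x_t-u)+\int G(|x-x'|)f'\,ds'=-vf+\int G(|x-x'|)f'\,ds'.$$
The curve $x$ is uniformly bi-Lipschitz, and each $s$-derivative of $x$ and $x_t$ is bounded by a power of $1/\ell$. So the right hand side of the equation for $f$ is a smooth map from a ball of radius $\ell^{N_0}$ in $H^4$ to $L^2$, and its second derivative is bounded by a power of $1/\ell$. This proves \eqref{feq}.

Now apply $\partial_s^k$ to \eqref{exact} at fixed $h=s'-s$, and put $\Pi=\partial_s^kf$. The factor $\tilde x_s'\wedge\tilde x_s$ vanishes at $h=0$, so the terms are sorted exactly as in the proof of Lemma~\ref{near}. The derivative $\Pi_s'$ occurs with the kernel $G(|\tilde x-\tilde x'|)$ times a factor equal to $1$ on the diagonal. After one integration by parts we obtain
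$$\Pi_t+\tilde v\Pi_s+\tilde c\,\Pi=\int G(|\tilde x-\tilde x'|)\Pi_s'\,ds'+H.$$
Here $H$ consists of weakly singular integrals of $\Pi$ and of terms bounded by $\|f\|_{H^{k-1}}$, with constants $C_k\ell^{-N_k}$. At $f=0$ the coefficients must agree with those of \eqref{feq}. They involve only a fixed number of derivatives of $x$. Therefore
$$\|\tilde v-v\|_{C^1}+\|\tilde c-(k+1)v_s\|_{L^\infty}\le C_k\ell^{-N}\|f\|_{H^4}\le C_k\ell,$$
where $N$ does not depend on $k$, and we take $N_0>N+1$.

By \eqref{jac}, $(\partial_t+v\partial_s)\log W=v_s-e_*$. So in $\frac d{dt}Y_k$ the multiples of $v_s$ cancel, since $(2k+1)+1-2(k+1)=0$. The local terms thus contribute at most $C_k\ell^{-\gamma/2}Y_k$. The symmetrization in Lemma~\ref{near}(4) turns the integral term into a weakly singular one. Finally, use \eqref{weak} with $\delta$ a high power of $\ell$, and interpolate $H^{k-1}$ between $L^2$ and $H^k$. This gives \eqref{Yk}, with a larger $N_k$.
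\end{proof}

We turn to the instability. Assume that $\int f\,ds=0$, which is preserved by \eqref{feq}. Use the coordinate $\sigma=\int_0^sds/\rho\in[-L,L]$, and put $g=\rho f$, so that $g\,d\sigma=f\,ds$. Let $\Omega_0=\ell^{-\gamma}/\gamma$, and introduce the long wave variables
$$\kappa=(2\gamma)^{1/6},\qquad\xi=\kappa^3\sigma,\qquad d\tau=\kappa^3\Omega_0\,dt,\qquad w=e^{-\gamma|\sigma|}=e^{-\kappa^3|\xi|/2}.$$
For $0\le\sigma\le L$ define
$$\Gamma=\kappa^3\int_{-\sigma}^\sigma g\,d\sigma,\qquad\mathsf d=g(\sigma)-g(-\sigma).$$
Up to a factor, $\Gamma$ is the area added within distance $\rho$ of the tip. It vanishes at both ends of the interval, and $\Gamma_\xi=g(\sigma)+g(-\sigma)$. We will see that to leading order
\begin{equation}\label{model}
\Gamma_\tau=-w\,\mathsf d,\qquad\mathsf d_\tau=-(w\Gamma_\xi)_\xi-w\Gamma.
\end{equation}
For $w=1$ this is the unstable equation $\Gamma_{\tau\tau}=\Gamma_{\xi\xi}+\Gamma$. The slow decay of $w$ traps its fastest mode near the tip and creates a spectral gap of size $\kappa^2$. The errors are only $O(\kappa^3)$.

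Recall that the first two eigenvalues of $-\partial_r^2+r$ on the half-line, with the Dirichlet condition, are $a_1=2.33\ldots$ and $a_2=4.08\ldots$, the absolute values of the first two zeros of the Airy function. Let $\Phi(\xi)$ be the function $\mathrm{Ai}(\kappa\xi-a_1)$, cut off smoothly where $\kappa\xi\sim\kappa^{-1}$ and normalized in $L^2(0,\infty)$. Put $\lambda=(1-3\kappa^2)^{1/2}$, $\lambda_1=(1-a_1\kappa^2)^{1/2}$, and
$$Y=\int\big(\mathsf d^2+\Gamma_\xi^2+(2\lambda^2-1)\Gamma^2\big)d\xi,\qquad M=\int\Phi\Big(\frac{\lambda_1\Gamma}w-\mathsf d\Big)d\xi.$$
We take $t$ so small that the support of $\Phi$ lies in $[0,\kappa^3L)$ and $\Lambda\le2\Omega_0$.

\begin{lem}\label{cone}
There is an absolute constant $K\ge4$ with the following property. Let $f$ be a smooth mean zero solution of \eqref{feq} on an interval of small positive times, with $\|Q\|_{L^2}\le\ell\|f\|_{L^2}$. If $M>0$ and $Y<KM^2$ initially, then these inequalities persist, and $\frac d{dt}M\ge\ell^{-\gamma}M$.
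\end{lem}

\begin{proof}
\textbf{Step 1.} We derive \eqref{model} with its errors. By \eqref{geom},
$$\rho\sim\ell e^{|\sigma|},\qquad\Omega=\Omega_0w(1+O(\gamma)),\qquad\varpi\lesssim e^{-2|\sigma|}+e^{-2(L-|\sigma|)}.$$
In the coordinate $\sigma$ the transport velocity is $\mu_*+\sigma_t=:\Omega_0b$. Here $|\sigma_t|+|D\sigma_t|\lesssim\ell^{-\gamma/2}$. By \eqref{mu} and $\|\eta\|_5\lesssim\gamma$, we have $b=w+O(\gamma)$ and $Db=O(\gamma)$.

Split $G(|x-x'|)=K_0+K_2$. The function $\psi_0=\Omega_0^{-1}\int K_0f'\,ds'$ satisfies $\|\psi_0\|_{L^2(d\sigma)}\lesssim\gamma\|g\|_{L^2(d\sigma)}$. The proof of Lemma~\ref{near}(4), with $s$ and $s'$ exchanged, gives
\begin{equation}\label{skew}
\Big|\int gD\psi_0\,d\sigma\Big|\lesssim\gamma\int g^2d\sigma.
\end{equation}
For $K_2$, expand in the smaller of $z$ and $z'$. By \eqref{arc},
\begin{gather*}
DK_2=1_{\rho'<\rho}\,DG(|z|)+O(m\rho^{-\gamma}),\\
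K_2(s,s')-K_2(-s,s')=1_{\rho'<\rho}\big[G(|z(s)|)-G(|z(-s)|)\big]+O(m\rho^{-\gamma}).
\end{gather*}
The bracket is $O(\rho^{-\gamma})$, and $DG(|z|)=-\rho^{-\gamma}(\sgn\sigma+O(\gamma+\varpi))$. The kernel $m$ is bounded on $L^2(d\sigma)$, and $\int_{\rho'<\rho}g'\,d\sigma'=\kappa^{-3}\Gamma$. Since $\Gamma$ vanishes at both ends, the Cauchy--Schwarz inequality gives $\|\varpi\kappa^{-3}\Gamma\|_{L^2(d\sigma)}\lesssim\|g\|_{L^2(d\sigma)}$.

Insert these formulas in \eqref{feq} and in its integral over $[-\sigma,\sigma]$. Using $\rho^{-\gamma}=\frac12\kappa^6\Omega$, we obtain
\begin{equation}\label{true}
\begin{split}
g_\tau&=-(bg-\psi_0)_\xi-\tfrac12\sgn(\xi)\,w\,\Gamma(|\xi|)+O(\kappa^3\sqrt Y),\\
\Gamma_\tau&=-w\,\mathsf d+O(\kappa^3\sqrt Y),
\end{split}
\end{equation}
with the errors measured in $L^2(d\xi)$. The contribution of $Q$ is much smaller than these errors, because $\|Q\|_{L^2}\le\sqrt\ell\,\|g\|_{L^2(d\sigma)}$ and $L\lesssim|\log\ell|$.

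\smallskip
\noindent\textbf{Step 2.} We show that $M$ grows at the rate $\lambda_1$. Up to a rapidly decaying cutoff error, $\Phi_{\xi\xi}=(\kappa^3\xi-a_1\kappa^2)\Phi$. Expanding $w^{-2}=e^{\kappa^3\xi}$ gives
$$\big\|(w\Phi_\xi)_\xi+w\Phi-\lambda_1^2\Phi/w\big\|_{L^2}\lesssim\kappa^4.$$
Insert \eqref{true} in $M_\tau$ and integrate by parts, using $\Phi(0)=\Gamma(0)=0$. The terms with $b-w$ and $\psi_0$ are $O(\gamma\sqrt Y)$, and we get
\begin{equation}\label{M}
M_\tau=\lambda_1M+O(\kappa^3\sqrt Y).
\end{equation}

\noindent\textbf{Step 3.} We show that everything else grows more slowly. The first two terms of $Y$ add up to $2\int g^2d\xi$, taken over the whole curve. By \eqref{true}, \eqref{skew} and $b_\xi=O(\kappa^3)$,
$$Y_\tau=-4\lambda^2\int w\,\Gamma\,\mathsf d\,d\xi+O(\kappa^3Y).$$
Completing the square, we find
\begin{equation}\label{square}
2\lambda Y-Y_\tau=2\lambda\int\Big((\mathsf d+\lambda w\Gamma)^2+\Gamma_\xi^2+\big(\lambda^2(1-w^2)-3\kappa^2\big)\Gamma^2\Big)d\xi+O(\kappa^3Y).
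\end{equation}
We claim that for an absolute constant $K'$, all small $\kappa$ and all $\Gamma\in H^1_0(0,\infty)$,
\begin{equation}\label{gap}
\int\big(\Gamma_\xi^2+\lambda^2(1-w^2)\Gamma^2\big)d\xi+K'\kappa^2\langle\Gamma,\Phi\rangle^2\ge4\kappa^2\|\Gamma\|_{L^2}^2.
\end{equation}
In the variable $r=\kappa\xi$, after division by $\kappa^2$, the potential is $\lambda^2\kappa^{-2}(1-e^{-\kappa^2r})$. It is increasing and tends to $r$ locally uniformly. Suppose that \eqref{gap} fails along a sequence $\kappa\to0$, $K'\to\infty$. Then the normalized counterexamples are bounded in $H^1$ and tight in $L^2$. A subsequence converges in $L^2$ to a unit vector which is orthogonal to $\mathrm{Ai}(r-a_1)$, and on which the form of $-\partial_r^2+r$ is at most $4$. This contradicts $a_2>4$.

Next, $\|(\lambda_1/w+\lambda w-2)\Phi\|_{L^2}\lesssim\kappa^2$, so the definition of $M$ gives
$$\langle\Gamma,\Phi\rangle^2\lesssim M^2+\kappa^4\|\Gamma\|_{L^2}^2+\|\mathsf d+\lambda w\Gamma\|_{L^2}^2.$$
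Apply \eqref{gap} to $\Gamma$ extended by zero. The last two terms above are absorbed in \eqref{square}, and we arrive at
\begin{equation}\label{Y}
Y_\tau\le(2\lambda+O(\kappa^3))Y+O(\kappa^2)M^2.
\end{equation}

\noindent\textbf{Step 4.} We have $2\lambda_1-2\lambda\ge\kappa^2/2$. If $Y=KM^2$ and $M>0$, then \eqref{M} and \eqref{Y} give
$$(Y-KM^2)_\tau\le\big(-K/2+O(1)+O(\kappa K^{3/2})\big)\kappa^2M^2<0,$$
provided that $K$ is large and then $\kappa$ is small. As long as $Y\le KM^2$ and $M>0$, \eqref{M} gives $M_\tau\ge M/2$. So both inequalities persist. It remains to note that $\kappa^3\Omega_0\ge2\ell^{-\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\textbf{Step 1.} We start a small perturbation at a time $t_0\in(0,t_1)$, where $t_1$ is small and does not depend on $t_0$. Fix $\Phi_0\in C_0^\infty(0,\infty)$ close to $\Phi$ in $L^2$. At $t=t_0$ take $g$ odd, with $\mathsf d=-c\,\Phi_0$ and $c>0$ small. Then $\Gamma=0$, $M>0$ and $Y\le2M^2$. Moreover, each norm $\|f\|_{H^k}$ is at most $M$ times a power of $1/\ell$. Consider the smooth patch solution with this datum, on an interval where
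\begin{equation}\label{boot}
\|f\|_{H^4}\le\ell^{N_0},\qquad\|Q\|_{L^2}\le\ell\|f\|_{L^2}.
\end{equation}
By Lemma~\ref{cone}, $M\sim\sqrt Y$, so $M$ and $\|f\|_{L^2}$ are comparable up to powers of $\ell$. For every $n$,
\begin{equation}\label{fast}
\frac d{dt}\log(M\ell^{-n})\ge\ell^{-\gamma}-n\ell^{-\gamma/2}\ge-\frac{n^2}4.
\end{equation}
By \eqref{Yk}, for large $n$ the function $I=Y_k\ell^nM^{-2}$ is bounded at $t_0$ and satisfies
$$\frac{dI}{dt}\le\big((C_k+n)\ell^{-\gamma/2}-2\ell^{-\gamma}\big)I+C\le C(I+1).$$
Thus there are exponents $n_k$ such that, uniformly in $t_0$ and $c$,
\begin{equation}\label{fk}
\|f\|_{H^k}\le C_k\ell^{-n_k}M.
\end{equation}
This holds for $k=4$, and for larger $k$ as soon as $\|f\|_{H^{k-1}}$ is uniformly bounded.

Fix a large $N$ and then a small $t_1$. By \eqref{fk} with $k=4$ and by \eqref{feq}, the condition $M\le2\ell^N$ implies \eqref{boot} with strict inequalities. Under this condition, \eqref{fast} gives $M\le C_n\ell^n$ for all $n$. So \eqref{fk} follows for every $k$ by induction. The solution therefore continues, as a smooth normal graph, until either $M=2\ell^N$ or $t=t_1$. On this interval
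\begin{equation}\label{flat}
\|f(t)\|_{H^k}\le C_{k,n}\,\ell(t)^n\qquad\text{for all }k,n,
\end{equation}
uniformly in $t_0$ and $c$. Also, $M\ell^{-N}$ is strictly increasing, by \eqref{fast} and the smallness of $t_1$.

\smallskip
\noindent\textbf{Step 2.} Fix $a\in(0,1]$. By uniqueness of smooth patches and the bounds \eqref{flat}, the solution depends continuously on $c$. Let $[0,c_*)$ be the largest interval of amplitudes for which it reaches $t_1$ with $M(t_1)<2\ell(t_1)^N$. Then $0<c_*<\infty$. The value $M(t_1)$ vanishes at $c=0$. It tends to $2\ell(t_1)^N$ as $c\to c_*$, since otherwise the interval could be extended. So for each $t_0$ we can choose $c$ such that
\begin{equation}\label{end}
M(t_1)=a\,\ell(t_1)^N.
\end{equation}

Now let $t_0\to0$. By \eqref{flat} and \eqref{exact}, a subsequence converges with all derivatives on compact subsets of $\T\times(0,t_1]$. The limit $f^a$ solves \eqref{exact} and satisfies \eqref{flat} and \eqref{end}. By \eqref{flat} and the equation, the corresponding displacement $X^a$ and all its derivatives in $s$ and $t$ are $O(\ell^n)$ for every $n$. Extend $X^a$ by zero to $t\le0$, and put $x^a=x+X^a$ and $x^0=x$. Then $x^a$ is a classical patch solution for $t\ne0$ and is continuous at $t=0$. Properties (1)--(3) follow from Proposition~\ref{base}.

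The solutions agree for $t\le0$. A small normal graph determines its function $f$, so by \eqref{end} the domains $P^a(t_1)$ are pairwise distinct. If two of the domains coincided at some time $t\in(0,t_1)$, they would coincide at $t_1$, by uniqueness of smooth patches. This proves (4).
\end{proof}

\begin{rem}
Equation \eqref{msqg} is invariant under time reversal combined with a reflection of the plane. So Theorem~\ref{main} also gives a continuum of distinct smooth patches whose classical evolutions arrive at exactly the same domain at their first singular time.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BC} A.~Bertozzi and P.~Constantin, \textit{Global regularity for vortex patches}, Commun. Math. Phys. \textbf{152} (1993), 19--28

\bibitem{BSV} T.~Buckmaster, S.~Shkoller and V.~Vicol, \textit{Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. \textbf{72} (2019), 1809--1874

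\bibitem{CFMS} \'A.~Castro, D.~Faraco, F.~Mengual and M.~Solera, \textit{Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation}, preprint, 2025

\bibitem{Chemin} J.-Y.~Chemin, \textit{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26} (1993), 517--542

\bibitem{CH} J.~Chen and T.~Y.~Hou, \textit{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I, II}, arXiv:2210.07191 and arXiv:2305.05660

\bibitem{CKY} K.~Choi, A.~Kiselev and Y.~Yao, \textit{Finite time blow up for a 1D model of 2D Boussinesq system}, Commun. Math. Phys. \textbf{334} (2015), 1667--1679

\bibitem{CFMR} D.~C\'ordoba, M.~Fontelos, A.~Mancho and J.~Rodrigo, \textit{Evidence of singularities for a family of contour dynamics equations}, Proc. Natl. Acad. Sci. USA \textbf{102} (2005), 5949--5952

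\bibitem{Denisov} S.~Denisov, \textit{The sharp corner formation in 2D Euler dynamics of patches: infinite double exponential rate of merging}, Arch. Ration. Mech. Anal. \textbf{215} (2015), 675--705

\bibitem{Elgindi} T.~Elgindi, \textit{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$}, Ann. of Math. \textbf{194} (2021), 647--727

\bibitem{Gancedo} F.~Gancedo, \textit{Existence for the $\alpha$-patch model and the QG sharp front in Sobolev spaces}, Adv. Math. \textbf{217} (2008), 2569--2598

\bibitem{GP} F.~Gancedo and N.~Patel, \textit{On the local existence and blow-up for generalized SQG patches}, Ann. PDE \textbf{7} (2021), arXiv:1811.00530

\bibitem{GSP} J.~G\'omez-Serrano and M.~Pasquariello, \textit{Self-similar solutions for the gSQG patch equations}, preprint arXiv:2610.32857

\bibitem{JZ} J.~Jeon and A.~Zlato\v s, \textit{Well-posedness and finite time singularity for touching g-SQG patches on the plane}, preprint arXiv:2509.01687

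\bibitem{JS} H.~Jia and V.~\v Sver\'ak, \textit{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. \textbf{268} (2015), 3734--3766

\bibitem{KRYZ} A.~Kiselev, L.~Ryzhik, Y.~Yao and A.~Zlato\v s, \textit{Finite time singularity for the modified SQG patch equation}, Ann. of Math. \textbf{184} (2016), 909--948

\bibitem{KS} A.~Kiselev and V.~\v Sver\'ak, \textit{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. \textbf{180} (2014), 1205--1220

\bibitem{KYZ} A.~Kiselev, Y.~Yao and A.~Zlato\v s, \textit{Local regularity for the modified SQG patch equation}, Comm. Pure Appl. Math. \textbf{70} (2017), 1253--1315

\bibitem{LH} G.~Luo and T.~Y.~Hou, \textit{Potentially singular solutions of the 3D axisymmetric Euler equations}, Proc. Natl. Acad. Sci. USA \textbf{111} (2014), 12968--12973

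\bibitem{OAI} OpenAI, \textit{Finite time blowup for the Euler equation}, preprint, 2026

\bibitem{Rayleigh} Lord Rayleigh, \textit{On the stability, or instability, of certain fluid motions}, Proc. London Math. Soc. \textbf{11} (1880), 57--70

\bibitem{SD} R.~Scott and D.~Dritschel, \textit{Scale-invariant singularity of the surface quasigeostrophic patch}, J. Fluid Mech. \textbf{863} (2019), R2

\bibitem{SWZ} F.~Shao, D.~Wei and Z.~Zhang, \textit{Finite-time blow-up for axisymmetric Euler equations with swirl}, preprint arXiv:2612.10322

\bibitem{Vishik} M.~Vishik, \textit{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid I, II}, preprints arXiv:1805.09426 and arXiv:1805.09440

\bibitem{Yud} V.~I.~Yudovich, \textit{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066

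\end{thebibliography}
\end{document}
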